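# Brownian jeu de taquin: a scaling limit for the infinite RSK dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The jeu de taquin map consumes the trees of the jeu de taquin forest of a Plancherel-random infinite Young tableau one at a time, in the order of the RSK input. We find the scaling limit of this dynamical system. Near entries of size $t$, and over $t^{1/4}$ iterations, it converges to a stationary Markov process on the Brownian web, driven by a Poisson process, in which each step turns a dual path into a forward path. We prove that this process is mixing. As applications, we determine the limit shape of the Romik–Śniady permutation, which compares the lifetimes of the trees with their bifurcation times, and we show that the fluctuations of Schensted insertion after $t$ random letters have a memory of order $t^{1/4}$ letters.

## 1. Introduction

### 1.1. Jeu de taquin forests and lifetimes

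Let $z_1,z_2,\dots$ be independent and uniform on $[0,1]$, and let $T$ be their infinite RSK recording tableau. Write $J$ for the jeu de taquin map, and $\lambda_k(t)$ for the RSK shape of $z_{k+1},\dots,z_t$. Since $J$ corresponds to deleting the first letter, $t\mapsto\lambda_k(t)$ is the growth process of $J^kT$ with its clock shifted by $k$. We use this common clock throughout, and put $\lambda(t)=\lambda_0(t)$.

The *position* of a box $(x,y)$ is $y-x$. A *corner* is a removable box, which we identify with its position. A *trajectory* $\mathbf p[t]$ starts at a corner of some $\lambda(t_0)$ and moves to each new box whose position differs from its own by one. Trajectories stay at corners and do not cross. They are the directed paths of the *jeu de taquin forest* of [RS26], and two of them lie in the same tree exactly when they merge. The box $\gamma_n[t]=\lambda_{n-1}(t)/\lambda_n(t)$ follows a trajectory of $J^{n-1}T$, its *sliding path*.

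Let $F$ be the distribution function of the semicircle law on $[-2,2]$.

**Theorem 1.1** (Romik–Śniady [RS15, RS26]). *Almost surely $F(\gamma_n[t]/\sqrt t)\to z_n$ for every $n$. The trees of the forest can be listed as $\tau_1,\tau_2,\dots$ so that every trajectory in $\tau_n$ eventually coincides with $\gamma_n$. The edges of $\tau_n$ survive the first $n-1$ applications of $J$, and the $n$-th application consumes the tree.*

We call $z_n$ the *direction* of $\tau_n$, and $n$ its *lifetime*. Its *bifurcation time* $b_n$ is the smallest entry it contains. Let $\sigma(k)$ be the lifetime of the tree with the $k$-th smallest bifurcation time.

On the basis of simulations, [RS26, Section 6] predicts that the forest is governed by coalescing Brownian motions and that $\mathcal N(t)=\#\{n:b_n\le t\}$ grows like $1.87\,t^{1/4}$. It also asks for a description of the permutation $\sigma$, and points out that $\sigma$ has no analogue in the Pólya web, the model of coalescing paths used there for comparison. Since lifetimes are defined by iterating $J$, we take the scaling limit of the map together with that of the forest.

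### 1.2. Brownian jeu de taquin and key results

A *web* is a family $W=(\pi_a)$ of continuous paths $\pi_a:[r_a,0]\to\mathbb R$ indexed by $a=(x_a,r_a)\in\mathbb Q\times\mathbb Q_{<0}$. Webs carry the product of the uniform topologies. In the *Brownian web*, whose law we denote by $\mathsf P$, the $\pi_a$ are coalescing standard Brownian motions with $\pi_a(r_a)=x_a$.

The *dual path* from $z\in\mathbb R$ is the continuous path $\hat\pi_z:(-\infty,0]\to\mathbb R$ with $\hat\pi_z(0)=z$ such that each $\pi_a-\hat\pi_z$ does not change sign and is nonzero at both ends of $[r_a,0]$. For fixed $z$, the Brownian web almost surely has a unique such path. It is a backward Brownian motion, and the forward paths reflect off it [STW00, SSS17].

Let $\Psi_zW$ be the web obtained by making this path absorbing: each $\pi_a$ is kept until it first meets $\hat\pi_z$, and is replaced by $\hat\pi_z$ afterwards. This operation will be the limit of prepending a letter to the input. Its inverse plays the role of $J$.

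**Definition 1.2** (Brownian jeu de taquin). A *Brownian jeu de taquin* consists of random webs $(W_s)_{s\ge0}$ and a Poisson process $\Pi$ of unit intensity on $\mathbb R\times(0,\infty)$ with the following properties. We call $s$ the *stage*.

- **(B1)** Each $W_s$ is a Brownian web, and $\Pi_{\le s}$ is independent of $\big((W_{s'})_{s'\ge s},\Pi_{>s}\big)$.
- **(B2)** For each $\omega=(z,s)\in\Pi$, the web $W_s$ has a dual path $\gamma_\omega$ from $z$, and $W_{s-}=\Psi_zW_s$.
- **(B3)** For each $a$, the path $\pi_a$ of $W_s$ is a right-continuous step function of $s$. It has finitely many jumps in bounded intervals, all at stages of points of $\Pi$.

The *tips* of a web are the elements of the sets $\mathrm{Tip}_r=\{\pi_{(x,r)}(0):x\in\mathbb Q\}$. The *depth* of $z$ is $d(z)=\sup\{|r|:z\in\mathrm{Tip}_r(W_0)\}$, with $\sup\emptyset=0$.

**Theorem 1.3** (The limit dynamics). *Brownian jeu de taquin exists and is unique in law. Moreover:*

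1. *$(W_s)$ is a stationary Markov process, and $W_0$ is a function of $(W_s,\Pi_{\le s})$.*
2. *For rational $r<0$, the points $(\gamma_\omega(r),s)$, for $\omega=(z,s)\in\Pi$, form a unit Poisson process independent of the paths of $W_0$ started at times $\ge r$.*
3. *Almost surely, the tips of $W_0$ are exactly the first coordinates of the points of $\Pi$.*
4. *For $f\in L^2(\mathsf P)$, $\mathbb E[f(W_0)\mid W_s]\to\mathbb Ef(W_0)$ in $L^2$ as $s\to\infty$.*

To rescale the tableau, define $v$ on $[0,1]$ by
$$v(F(u))=\frac{(4-u^2)^{3/2}}{12\pi}\qquad(|u|\le2).$$
Fix $\alpha\in(0,1)$ and a large $N$. We represent a trajectory $\mathbf p$ by the path
$$r\longmapsto N\big(F(\mathbf p[t]/\sqrt t)-\alpha\big),\qquad t=t(r)=v(\alpha)^2N^4/r^2,$$
interpolated between integer times and extended by continuity to $r=0$. Let $\gamma_n^N$ represent $\gamma_n$. It ends at $\zeta_n=N(z_n-\alpha)$.

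Let $W^{N,k}$ be the web whose path $\pi_a$ represents the trajectory of $J^kT$ started at time $\lfloor t(r_a)\rfloor$ from the corner whose rescaled position is nearest to $x_a$. Ties are broken to the left.

**Theorem 1.4** (Scaling limit of the RSK dynamics). *As $N\to\infty$, jointly in law and for any finite set of stages $s$,*
$$W^{N,\lfloor sN\rfloor}\to W_s,\qquad \sum_n\delta_{(\zeta_n,\ n/N,\ \gamma^N_n,\ v(\alpha)N^2b_n^{-1/2})}\to\sum_{\omega=(z,s)\in\Pi}\delta_{(z,\ s,\ \gamma_\omega,\ d(z))}.$$
*The point processes converge over bounded sets of $(z,s)$, and the paths converge locally uniformly. The limits for distinct values of $\alpha$ are independent.*

The first application concerns $\sigma$. Let $\xi$ have the law of $s\sqrt{d(z)}$ at a typical point $(z,s)$ of $\Pi$. Lemma 6.2 makes this precise and shows that $\xi>0$, $\mathbb E\xi=\pi^{-1/2}$ and $\mathbb E\xi^2\le1$. With $U$ uniform on $[0,1]$ and independent of $\xi$, put
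$$K=\int_0^1\frac{dz}{\sqrt{\pi v(z)}}=\frac{\sqrt6}{\pi}B\big(\tfrac12,\tfrac34\big)=1.86837\ldots,\qquad \Theta=\frac{\xi}{K\sqrt{v(U)}}.$$
Note that $\mathbb E\Theta=1$.

**Theorem 1.5** (Lifetimes and bifurcation times).

1. *$(z_n,\ b_n/n^4)$ converges in law to $(U,\ v(U)^2/\xi^4)$.*
2. *$t^{-1/4}\mathcal N(t)\to K$ in $L^1$.*
3. *$\frac1N\sum_k\delta_{(k/N,\,\sigma(k)/N)}$ converges vaguely, in probability, to the deterministic measure $\int_0^\infty\mathbb P\big((s/\Theta,s)\in\cdot\big)\,ds$.*
4. *The empirical law of $\sigma(k)/k$ over $k\le N$ converges in probability to the size-biased law of $\Theta$. The mass this law gives to $(x,\infty)$ is asymptotic to $4\,\mathbb E\xi^2/(K^2x)$, so its mean is infinite.*

The second application concerns finite RSK. Fix $\alpha\in(0,1)$ and let $u=F^{-1}(\alpha)$. Let $X_t$ be the content $x-y$ of the box created by row-inserting $\alpha$ into the insertion tableau of $z_1,\dots,z_t$. Put $Y_t=t^{-1/4}(X_t-u\sqrt t)$. Let $\tilde Y_t$ be the same quantity after the last $k$ of the $t$ letters have been resampled.

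**Theorem 1.6** (The memory of Schensted insertion). *If $k/t^{1/4}\to0$, then $Y_t-\tilde Y_t\to0$ in probability. If $k/t^{1/4}\to\infty$, then $(Y_t,\tilde Y_t)$ converges in law to two independent centered Gaussians of variance $\frac\pi3\sqrt{4-u^2}$. The same dichotomy, with threshold $k\asymp N$, holds for the web $W^{N,0}$ when the first $k$ letters are resampled.*

### 1.3. Related constructions and results

Laws of large numbers for sliding paths appear in [RS15, MaS19]. Marciniak and Śniady [MS23] proved Gaussian fluctuations of row insertion under hypotheses on the shape. They left the central limit theorem for $Y_t$, and a Donsker theorem for the sliding path, as conjectures. Our Lemma 3.1 is a martingale version of the first two of their cumulant formulas [MS24], and its proof uses their idea of inserting a monotone run.

The limit of a single forest (Section 4) is an input to our results. We prove it because we know of no published proof. The solvable Pólya web is studied in [Urb26].

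The Brownian web is due to Arratia and to Tóth and Werner, and was developed by Fontes, Isopi, Newman and Ravishankar; see the survey [SSS17]. In the *dynamical Brownian web* [HW09, NRS10], points where forward and dual paths touch are switched independently. In contrast, $\Psi_z$ switches all such points along one path at once.

Our rigidity estimate uses Nekrasov's loop equation [Nek16], in the spirit of [GH19, BMP22]. The slow time change in Section 7.1 follows Mountford [Mou95] and Ramírez–Varadhan [RV96].

### 1.4. Structure of the paper

Section 2 is combinatorial. Section 3 attaches a martingale to each trajectory and proves the estimates on Plancherel diagrams that control it. Section 4 treats a single forest, and Section 5 constructs the dynamics. Section 6 completes the proofs of Theorems 1.4 and 1.5. Section 7 proves Theorem 1.3(4) and Theorem 1.6. Section 8 lists open problems. Standard facts about RSK are taken from [Ful97].

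## 2. Trajectories, slides and Knuth classes

**Lemma 2.1** (Effect of one slide).

(a) *The corners of $\lambda_0(t)$ and $\lambda_1(t)$ at distance more than $1$ from $\gamma_1[t]$ are the same. The trajectories of $T$ and $JT$ from a common corner agree until the former merges with $\gamma_1$.*

(b) *A trajectory of $JT$ stays strictly on one side of $\gamma_1$.*

*Proof.* Let $g=\gamma_1[t]$. Removing this box affects only the corners at $g$ and $g\pm1$. Suppose that $\lambda_0$ next gains a box at $c$. By the definition of sliding there are two cases. If $|c-g|\ne1$, then $\gamma_1$ stays put and $\lambda_1$ gains the same box. If $|c-g|=1$, then $\gamma_1$ moves to $c$ and $\lambda_1$ gains the box at $g$.

(a) A common corner $y$ has $|y-g|\ge2$. In the first case the two trajectories make the same move. In the second, that of $JT$ stays put, and that of $T$ either stays put or merges with $\gamma_1$ at $c$.

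(b) The position $g$ is addable in $\lambda_1(t)$, so it is not a corner. To change sides, the trajectory would have to jump from $g\pm1$ to $g$ while $\gamma_1$ makes the opposite jump. This is impossible, since a corner of $\lambda_1(t)$ at $g\pm1$ does not become an addable position when the box at $g$ is added. ∎

Let $\mathcal Z_t=\{z_n:b_n\le t\}$. This is the set of directions of the trajectories from the corners of $\lambda(t)$.

**Lemma 2.2** (Trees and first letters). *Almost surely, $\mathcal Z_t$ is the set of first letters of the words Knuth equivalent to $z_1\cdots z_t$.*

*Proof.* Replace $z_1\cdots z_t$ by an equivalent word $w$. The shapes from time $t$ on are unchanged, so from that time the new sliding path is a trajectory of $T$. Its direction is $w_1$, because Theorem 1.1 holds simultaneously for all finite rearrangements of the input. The recording tableau of $w$ can be any standard tableau of shape $\lambda(t)$, so the sliding path can be made to pass through any corner. ∎

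## 3. The transition measure

### 3.1. The martingale of a trajectory

For a diagram $\lambda$, let $x$ range over its addable positions and $y$ over its corners. Let $f^\lambda$ count its standard tableaux. The transition and cotransition probabilities are
$$p_x=\frac{f^{\lambda+x}}{(|\lambda|+1)f^\lambda},\qquad q_y=\frac{f^{\lambda-y}}{f^\lambda}.$$
The chain $\lambda(t)$ moves forward according to $p$ and backward according to $q$. Let $\mathcal F_t$ be its filtration. We use Kerov's formulas [Ker00]:
$$G_\lambda(w)=\frac{\prod_y(w-y)}{\prod_x(w-x)}=\sum_x\frac{p_x}{w-x},\qquad \frac1{G_\lambda(w)}=w-\sum_y\frac{|\lambda|q_y}{w-y},$$
$$G_{\lambda+x}(w)=G_\lambda(w)\big(1+\kappa(w-x)\big),\qquad\kappa(d)=\frac1{d^2-1}.\tag{3.1}$$

**Lemma 3.1** (Conditional mean and variance). *Let $\mathbf p$ start from an $\mathcal F_{t_0}$-measurable corner and have direction $Z$. For $t\ge t_0$ and $y=\mathbf p[t]$,*
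$$M_t:=\mathbb E[Z\mid\mathcal F_t]=\sum_{x<y}p_x,\qquad V_t:=\operatorname{Var}(Z\mid\mathcal F_t)=\sum_{x<y<x'}\frac{p_xp_{x'}}{x'-x+1}.$$

*Proof.* By the Markov property, the conditional law of $Z$ depends only on $\lambda=\lambda(t)$ and $y$. It is therefore the law of $z_1$ given $\lambda_0(t)=\lambda$ and $\lambda_1(t)=\lambda-y$. Reversing and complementing a word preserves its shape. So this is also the law of $1-z_t$ given $\lambda(t)=\lambda$ and $\lambda(t-1)=\lambda-y$.

The $k$-th moment of this law is $k!$ times the conditional probability that $z_t<z_{t+1}<\dots<z_{t+k}$. By the row bumping lemma, this event says that $y$ and the positions of the next $k$ boxes form a decreasing sequence. The case $k=1$ gives $M_t$.

For $k=2$, use (3.1). After a box is added at $x$, an old position $x'<x$ has mass $p_{x'}(1+\kappa(x-x'))$, and the position $x-1$ has mass $-G_\lambda(x-1)/2$. The second moment is thus
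$$\sum_{\substack{x,x'<y\\x\ne x'}}p_xp_{x'}\big(1+\kappa(x-x')\big)+\sum_{x<y}\sum_{x'}\frac{p_xp_{x'}}{x'-x+1}.$$
Since $\frac1{1+d}+\frac1{1-d}=-2\kappa(d)$, this equals $M_t^2$ plus the stated value of $V_t$. ∎

Formula (3.1) also gives the jump of $M$ when a box is added at $x$:
$$\Delta M=\sum_{x'<y}p_{x'}\kappa(x-x')\quad(x>y),\qquad \Delta M=-\sum_{x'>y}p_{x'}\kappa(x-x')\quad(x<y).\tag{3.2}$$

### 3.2. Regular diagrams

Fix $\eta=10^{-3}$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(t^{-A})$ for every $A$.

**Definition 3.2** (Regular diagram). A diagram with $t$ boxes is *regular* if:

- **(R1)** every addable position satisfies $|x|\le3\sqrt t$ and $t^{-1/2-\eta}\le p_x\le t^{-1/2+\eta}$;
- **(R2)** for all $u$, both $\sum_{x\le u}p_x$ and $\sum_{y\le u}q_y$ are within $t^{-2/7}$ of $F(u/\sqrt t)$;
- **(R3)** at every corner, the sums of Lemma 3.1 satisfy $|V-t^{-1/2}v(M)|\le t^{-5/8}$.

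**Proposition 3.3** (Rigidity). *The diagram $\lambda(t)$ is regular w.o.p.*

*Proof.* **Step 1: The loop equation.** First let $\lambda$ have the Poissonized law $P(\lambda)=e^{-t}t^{|\lambda|}(f^\lambda/|\lambda|!)^2$. Take $w=u+ih$ with $|u|\le4\sqrt t$ and $h\ge2$, and set
$$\chi=tG+\frac1G-w=\sum_x\frac{tp_x}{w-x}-\sum_y\frac{|\lambda|q_y}{w-y}.$$
We have $P(\lambda)\,t\,p_x(\lambda)=P(\lambda+x)\,(|\lambda|+1)\,q_x(\lambda+x)$. Writing $\Delta_x\phi=\phi(\lambda+x)-\phi(\lambda)$, we get for $\phi$ of polynomial growth
$$\mathbb E[\chi\phi]=-\mathbb E\sum_x\frac{tp_x}{w-x}\,\Delta_x\phi.$$

Put $H=t|G|+\sqrt t$. Then $H\le|\chi|+C\sqrt t$. For $h\ge\sqrt t$ this follows from $|G|\le1/h$. For $h<\sqrt t$ it follows from the definition of $\chi$, since one of $t|G|$ and $1/|G|$ is at most $\sqrt t$.

By (3.1), $|\Delta_x\chi|\le2(t|G|+1/|G|)/|w-x|^2$. Also $\sum_xp_x/|w-x|^2=|\operatorname{Im}G|/h$. Hence
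$$\sum_x\frac{tp_x|\Delta_x\chi|}{|w-x|}\le\frac{2H^2}{h^2},\qquad|\Delta_x\chi|\le C\Big(|\chi|+\frac Hh\Big).$$
Taking $\phi=\chi^{m-1}\bar\chi^m$ gives
$$\mathbb E|\chi|^{2m}\le C_m\,\mathbb E\big[(H/h)^2(|\chi|+H/h)^{2m-2}\big].$$
By Hölder's inequality, $\|\chi\|_{2m}\le C_m\|H\|_{2m}/h$. So $\|\chi\|_{2m}\le C_m\sqrt t/h$ once $h$ exceeds a constant depending on $m$.

Conditioning on $|\lambda|=t$ costs a factor $O(\sqrt t)$, and then $\chi$ is $2t$-Lipschitz in $w$. Put $\delta=\eta/2$. A union bound over a fine net shows that, w.o.p.,
$$|\chi(u+ih)|\le t^{1/2+\delta}/h\qquad(|u|\le4\sqrt t,\ \ t^\delta\le h\le t).\tag{3.3}$$

**Step 2: Property (R1).** The bound on $|x|$ is the usual first moment estimate for monotone subsequences. At $h=t^\delta$, (3.3) gives $t|G|+1/|G|\le C\sqrt t$. Taking imaginary parts in Kerov's formulas at $u=x$ and $u=y$ gives $p_x,q_y\le Ct^{-1/2+\delta}$. Since $|1/G_{\lambda+x}|\le2/|G_\lambda|$, the same argument gives
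$$1/p_x=(t+1)\,q_x(\lambda+x)\le Ct^{1/2+\delta}.$$

**Step 3: Property (R2).** Let $u$ be a half-integer with $|u|\le(2-t^{-1/5})\sqrt t$. Then
$$\sum_{x\le u}p_x=\frac12+\frac1\pi\int_0^\infty\operatorname{Re}G(u+ih)\,dh.$$
We compare this with the same formula for the semicircle law dilated by $\sqrt t$, whose Cauchy transform we call $G_*$.

Let $h_0=t^{1/5+2\delta}$. By Step 2, the range $h\le h_0$ contributes $O(t^{-1/2+\delta}h_0\log t)$ to either integral. For $h\ge t$ we have $|G-G_*|\le C\sqrt t/h^2$.

For the middle range, let $\mathfrak m$ be the inverse of $g\mapsto g+1/g$ on the lower half-plane. It is analytic off the real rays $(-\infty,-2]$ and $[2,\infty)$, and
$$\sqrt t\,G(w)=\mathfrak m\big((w+\chi)/\sqrt t\big),\qquad\sqrt t\,G_*(w)=\mathfrak m(w/\sqrt t).$$
By (3.3), $\chi/\sqrt t=o(t^{-1/5})$. On the segment joining the two arguments we therefore have $|\mathfrak m'(\theta)|=|\mathfrak m(\theta)|\,|\theta^2-4|^{-1/2}\le Ct^{1/10}$. Thus $|G-G_*|\le Ct^{-2/5+\delta}/h$.

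The total error is $O(t^{-3/10+4\delta})$. Monotonicity extends this to all $u$, because the omitted edge intervals have semicircle mass $O(t^{-3/10})$. The cotransition measure has Cauchy transform $G-\chi/t$, so the same argument applies to it.

**Step 4: Property (R3).** We have
$$\iint_{a<u<b}\frac{dF(a)\,dF(b)}{b-a}=v(F(u)),$$
since both sides vanish at $-2$ and have derivative $-uF'(u)/2$. In particular $v$ is Lipschitz.

Let $\ell=t^{5/14}$. Replacing the kernel in $V$ by $\min(1/\ell,1/(x'-x))$ changes $V$ by $O(t^{-1+2\eta}\ell)$, by (R1). The same holds for the semicircle integral. The new kernel has variation $O(1/\ell)$ in each variable, so by (R2) passing to the semicircle law costs $O(t^{-2/7}/\ell)$. Both errors are $O(t^{-9/14+2\eta})$. Finally, $|M-F(y/\sqrt t)|\le t^{-2/7}$. ∎

From now on, martingales are tacitly stopped at the first time after their start at which the diagram is irregular. This time is infinite w.o.p., so the stopping affects none of our conclusions. The estimates also apply, uniformly, to $J^kT$ for $k=O(N)$, since the clock shift $k$ is negligible at times $t\gtrsim N^4$.

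## 4. The scaling limit of a single forest

### 4.1. Quadratic variation

Consider trajectories started at $\mathcal F_{t_0}$-measurable corners, with brackets counted from $t_0$. Let $g$ be the distance between the two addable positions next to $y=\mathbf p[t]$. By (3.2) and (R1),
$$|\Delta M|\le\frac{Ct^{-1/2+\eta}}{\max(g,|x-y|)},\qquad d\langle M\rangle_t\le\frac{Ct^{-3/2+3\eta}}g,\tag{4.1}$$
where $d\langle M\rangle_t$ is the conditional variance of one step.

**Lemma 4.1** (One trajectory). *W.o.p., for all $t\ge t_0$,*
$$|M_t-M_{t_0}|\le t_0^{-1/5},\qquad\langle M\rangle_t=v(M_{t_0})\big(t_0^{-1/2}-t^{-1/2}\big)+O(t_0^{-11/20}).$$

*Proof.* The first claim follows from (4.1) and Freedman's inequality. With (R3), it gives $V_t=v(M_{t_0})t^{-1/2}+O(t_0^{-5/8})$.

The process $\langle M\rangle+V$ is a martingale. Sample it at $\lceil t_0^{1/8}\rceil$ times, ending at $\infty$, whose inverse square roots are equally spaced up to rounding. By (4.1) and the estimate for $V$, the sampled increments of both $\langle M\rangle$ and $V$ are $O(t_0^{-5/8+4\eta})$ w.o.p., and they are always $O(1)$. Azuma's inequality, applied after truncation, bounds the fluctuation of the sampled martingale by $t_0^{-9/16+5\eta}$ w.o.p. Monotonicity of $\langle M\rangle$ covers the intermediate times. ∎

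The next lemma shows that two trajectories are almost uncorrelated up to the moment they merge, however close they come before that.

**Lemma 4.2** (Two trajectories). *Let $\rho\le\infty$ be the merging time of two trajectories with martingales $M,M'$. With probability $1-O(t_0^{-2/5})$,*
$$\sum_{t_0\le t<\rho}|d\langle M,M'\rangle_t|\le Ct_0^{-1/2-\eta}.$$

*Proof.* Let $y<y'$ be the positions, and put $D=M'-M\ge0$. If $y'-y\ge t^{5\eta}$, the first bound in (4.1) gives $|d\langle M,M'\rangle_t|\le Ct^{-3/2-\eta}$. If $g\ge t^{8\eta}$, the second bound and Cauchy–Schwarz give the same estimate. These steps contribute $O(t_0^{-1/2-\eta})$.

Call the remaining steps *close*. At a close step $D\le t^{-1/2+6\eta}$. By (3.2), a box at the addable position just left of $y$ increases $D$ by at least $t^{-1/2-\eta}/g^2$. So $d\langle D\rangle_t\ge t^{-3/2-35\eta}$, and therefore
$$|d\langle M,M'\rangle_t|\le Ct^{38\eta}\,d\langle D\rangle_t.$$

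Fix a dyadic time interval $[\theta,2\theta)$ and put $h=\theta^{-1/2+6\eta}$, which exceeds the jumps of $D$. Let $\psi(d)=d(4h-d)$ for $d\le2h$, and $\psi(d)=4h^2$ otherwise. Then $\psi(D)$ is a supermartingale, with drift $-d\langle D\rangle$ whenever $D\le h$. The expected bracket accumulated at close steps in this interval is thus at most $4h^2$.

Summing over dyadic intervals, the close steps contribute $O(t_0^{-1+50\eta})$ in expectation. Markov's inequality completes the proof. ∎

**Lemma 4.3** (Probability of never merging). *Fix $c>0$. Take consecutive corners of $\lambda(t)$, chosen $\mathcal F_t$-measurably, with addable position $x$ between them. On $\{v(M_t)\ge c\}$, the conditional probability that their trajectories never merge is at most*
$$(1+o(1))\frac{p_x\,t^{1/4}}{\sqrt{\pi v(M_t)}}+\mathcal E,\qquad\mathbb E\mathcal E=O(t^{-2/5}),$$
*uniformly in the choice.*

*Proof.* The martingale $D$ starts at $p_x$. Embed it in a Brownian motion by Skorokhod's construction [HH80, Appendix I]. Each step is realized by exiting a random interval whose endpoints are possible next values of $D$. The Brownian motion therefore stays nonnegative throughout the total embedding time $\Sigma$.

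The second moment of $\Sigma-\langle D\rangle_\infty$ is at most $C\sum\mathbb E(\Delta D)^4=O(t^{-3/2+5\eta})$. Combine Chebyshev's inequality with Lemmas 4.1 and 4.2. Outside an event of probability $O(t^{-2/5})$, never merging forces $\Sigma\ge(2-o(1))\,v(M_t)\,t^{-1/2}$. A Brownian motion from $p_x$ stays nonnegative for time $\theta$ with probability at most $p_x\sqrt{2/(\pi\theta)}$. ∎

### 4.2. Convergence of paths and trees

We use the following facts about the Brownian web [SSS17, NT15].

- Its law is characterized by the paths being continuous martingales in their joint filtration, with $\langle\pi_a,\pi_b\rangle_r=(r-\rho_{ab})_+$. Here $\rho_{ab}$ is the first meeting time.
- Its paths are locally equicontinuous. The dual paths form a reversed Brownian web, which determines the forward one.
- The sets $\mathrm{Tip}_r$ increase with $r$ and have intensity $(\pi|r|)^{-1/2}$. The expected number of tips reached from $[x,x']\times\{r\}$ is $1+(x'-x)(\pi|r|)^{-1/2}$.

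**Proposition 4.4** (Limit of one forest). *$W^{N,0}$ converges in law to the Brownian web, with independent limits for distinct $\alpha$. Jointly, for rational $r<0$, the set $N(\mathcal Z_{t(r)}-\alpha)$ converges to $\mathrm{Tip}_r$ as a counting measure.*

*Proof.* By (R2), the path with index $a$ starts at $x_a+o(1)$ and is uniformly within $o(1)$ of the martingale $N(M_{t(r)}-\alpha)$. These martingales are bounded in $L^2$ by (R3), and their jumps tend to zero. By Lemma 4.1, their brackets converge to $r-r_a$. By Lemma 4.2, their cross brackets are $(r-\rho^N_{ab})_++o(1)$, where $\rho^N_{ab}$ is the rescaled merging time, set to $0$ if there is no merging.

By the martingale central limit theorem, the family is tight. In any limit, the paths are continuous martingales with cross brackets $(r-\rho_{ab})_+$, where $\rho_{ab}=\lim\rho^N_{ab}$ [JS03, Chapters VI and VIII]. The martingale $\pi_a-\pi_b$ does not change sign, so it is absorbed at its first zero. Hence $\rho_{ab}$ is no later than that zero. If $\rho_{ab}<0$, the paths do meet at $\rho_{ab}$. So $\rho_{ab}$ is the first meeting time, and the limit is the Brownian web.

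For distinct $\alpha$, use the common clock $-N^2t^{-1/2}$. The cross brackets between the families vanish in the limit, and the same characterization gives independence.

Now count the trees that contain a corner between the starting corners of $(x,r)$ and $(x',r)$. Distinct limiting tips come from distinct trees, so this count is asymptotically at least its Brownian counterpart. There are $O(N)$ corners in this range, and the mass between them is $(x'-x+o(1))/N$. By Lemma 4.3, the expected count is at most $1+(x'-x)(\pi|r|)^{-1/2}+o(1)$, which is the Brownian mean. Hence the two counts agree with probability tending to one. Letting $x\to-\infty$ and $x'\to\infty$ proves the last claim, since trajectories do not cross. ∎

**Proposition 4.5** (Upper bound on the number of trees). *$\limsup t^{-1/4}\,\mathbb E\mathcal N(t)\le K$.*

*Proof.* Fix $\varepsilon>0$. By Lemma 4.1, a trajectory with direction in $[\varepsilon,1-\varepsilon]$ has $M_t\in[\varepsilon/2,1-\varepsilon/2]$ w.o.p. Summing Lemma 4.3 over the $O(\sqrt t)$ such corners gives a Riemann sum, so
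$$\mathbb E|\mathcal Z_t\cap[\varepsilon,1-\varepsilon]|\le(K+o(1))\,t^{1/4}.$$

Knuth equivalence survives the deletion of all letters outside an interval. By Lemma 2.2, every element of $\mathcal Z_t\cap[0,\varepsilon]$ is therefore a possible first letter for the subword of letters in $[0,\varepsilon]$. This subword is i.i.d. and has length at most $2\varepsilon t$ w.o.p. The same applies to $[1-\varepsilon,1]$. Thus
$$\mathbb E\mathcal N(t)\le(K+o(1))\,t^{1/4}+2\,\mathbb E\mathcal N(2\varepsilon t).$$
If $2(2\varepsilon)^{1/4}<1$, induction shows that $t^{-1/4}\mathbb E\mathcal N(t)$ is bounded. Its upper limit is then at most $K/(1-2(2\varepsilon)^{1/4})$. Let $\varepsilon\to0$. ∎

## 5. Evolution of the rescaled forest

A *window* is a set $I\times[-R,0]$, with $I$ a bounded open interval. Two webs *agree in the window* if, for each $a$ in it, their paths $\pi_a$ coincide until they first leave $I$.

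### 5.1. A single slide

**Lemma 5.1** (Distant letters). *The path $\gamma_1^N$ meets a given window with probability $O(1/N)$. For each $S$, the largest $|\zeta_n|$ among the $n\le SN$ for which $\gamma_n^N$ meets the window is tight.*

*Proof.* Enlarge the window by $1$, and let $\rho$ be the first integer time at which $\gamma^N_1$ is in the enlarged window. By (R2) and (R3), the conditional mean and variance of $\zeta_1$ at time $\rho$ are bounded. Chebyshev's inequality gives
$$\mathbb P(\rho<\infty,\ |\zeta_1|>L)\le CL^{-2}\,\mathbb P(\rho<\infty)+o(1/N).$$
Also $\mathbb P(|\zeta_1|\le L)\le2L/N$. Choosing $L$ with $CL^{-2}\le\frac12$ gives $\mathbb P(\rho<\infty)=O(1/N)$. Substituting this back and summing over $n\le SN$ proves the second claim. ∎

**Lemma 5.2** (Limit of one slide). *Conditionally on $|\zeta_1|\le L$,*
$$(\zeta_1,W^{N,1},\gamma_1^N,W^{N,0})\to(\zeta,W,\hat\pi_\zeta,\Psi_\zeta W)$$
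*in law, where $\zeta$ is uniform on $[-L,L]$ and $W$ is an independent Brownian web.*

*Proof.* The letter $z_1$ is independent of $JT$. So the first two coordinates converge, and we may assume that they converge almost surely. The conditioning event has probability $2L/N$, so regularity still holds w.o.p.

**Step 1: The sliding path.** If $a$ lies to the right of $\hat\pi_\zeta$, then $\pi_a(0)>\zeta$. By Lemma 2.1(b), the corresponding path of $W^{N,1}$ lies to the right of $\gamma_1^N$ for large $N$. The same holds on the left.

Given $r\le0$ and $\varepsilon>0$, equicontinuity provides one such path on each side, started just before $r$ and within $\varepsilon$ of $\hat\pi_\zeta$ near time $r$. A compactness argument gives $\gamma_1^N\to\hat\pi_\zeta$ locally uniformly.

**Step 2: The other paths.** Fix $a$. Since $\hat\pi_\zeta(r_a)\ne x_a$, the two discrete webs use the same starting corner for large $N$. By Lemma 2.1(a), the path of $W^{N,0}$ converges to $\pi_a$ before the first meeting of $\pi_a$ with $\hat\pi_\zeta$. It remains to show that, once this path is close to $\gamma_1^N$, it stays close.

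Both paths represent trajectories of $T$. Under the unconditioned law, their difference is within $o(1)$ of a martingale of constant sign. Consider the first time that this martingale has modulus at most $\varepsilon^2$ while $\gamma_1^N$ is in a large fixed window. By Lemma 5.1, this time is finite with probability $O(1/N)$. By the maximal inequality, the modulus later exceeds $\varepsilon$ with conditional probability at most $\varepsilon$.

After conditioning on $|\zeta_1|\le L$, the probability of such a separation is therefore $O(\varepsilon)$. Let $\varepsilon\to0$, and then enlarge the window. ∎

### 5.2. Construction of the limit

**Proposition 5.3** (Limit points). *The objects of Theorem 1.4, with the bifurcation times omitted, are tight. Every limit point is a Brownian jeu de taquin.*

*Proof.* Give the point $(\zeta_n,n/N)$ the mark $(W^{N,n},\gamma_n^N,W^{N,n-1})$. The points converge to a unit Poisson process $\Pi$. By Lemma 5.2, the marks over bounded sets are tight. Any limit has intensity $dz\,ds\,\mathsf P(dW)$, with marks $(W,\hat\pi_z,\Psi_zW)$.

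Include also the webs at a countable dense set of stages, and the tight variables of Lemma 5.1 for a countable exhaustion by windows. Pass to a convergent subsequence, realized almost surely. We obtain countably many limit webs, ordered by stage.

Fix $a$. By Gaussian tail bounds, $\int\mathsf P(\hat\pi_z\text{ meets }\pi_a)\,dz<\infty$. So in a bounded range of stages, only finitely many points have two webs in their mark that differ at $a$.

We claim that two limit webs not separated by such a point have the same path $\pi_a$. Take any window containing $a$. By Lemmas 5.1 and 2.1(a), there is a finite $L$ such that slides with $|\zeta_n|>L$ in this range of stages do not alter the web in a slightly larger window. Hence, in the limit, the web in our window changes only at the finitely many points with $|z|\le L$. None of those between our two webs changes $\pi_a$. So the two paths agree until they leave the window. The window was arbitrary, which proves the claim.

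Define $W_s$ for all $s$ by right limits. The claim gives (B2) and (B3). The letters $z_1,\dots,z_{\lfloor sN\rfloor}$ are independent of $J^{\lfloor sN\rfloor}T$. With Proposition 4.4, this gives (B1) on the dense set of stages, and right-continuity extends it to all stages. ∎

### 5.3. Propagation of information and uniqueness

In any Brownian jeu de taquin, $W_s$ is predictable as $s$ decreases. So (B1) gives the compensation formula
$$\mathbb E\sum_{(z,s)\in\Pi}\phi(z,s,W_s)=\iint\mathbb E\,\phi(z,s,W_0)\,dz\,ds\qquad(\phi\ge0).\tag{5.1}$$
We will also need *accelerated* copies. These are obtained by a deterministic change of stage with speed in $[1,2]$.

**Lemma 5.4** (Cone of dependence). *Fix a window $I_0\times[-R,0]$ and $\varepsilon>0$. There is a constant $C$ such that the following holds for every $S$. Couple a Brownian jeu de taquin $(W,\Pi)$ in any way with a possibly accelerated one $(W',\Pi')$. Outside an event of probability $\varepsilon$, the two conditions*

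- *$W_S$ and $W'_S$ have the same paths started at times $\ge-R$,*
- *$\Pi=\Pi'$ in the cone $\{s\le S,\ |z|\le C(s+2)\log(s+2)\}$*

*imply that $W_s$ and $W'_s$ agree in the window for all $s\le S$.*

*Proof.* **Step 1: Ranges.** Assign to $\omega=(z,s)$ the open interval $I(\omega)$ with center $z$ and radius $A\sqrt{\log(2+|z|+s)}$. By (5.1), the expected number of points, in either system, whose path leaves $I(\omega)$ during $[-R,0]$ is at most a constant times
$$\iint(2+|z|+s)^{-A^2/2R}\,dz\,ds.$$
Choose $A$ so that this expectation is below $\varepsilon/2$, and assume that there is no such point.

**Step 2: A growing interval.** Starting from $I_0$, define $I_s$ for increasing $s$. Call $\omega=(z,s)\in\Pi$ *relevant* if $I(\omega)$ meets $I_{s-}$, and in that case put $I_s=I_{s-}\cup I(\omega)$.

Let $m$ be a large integer. While $s\le m$ and $I_s\subset[-m^2,m^2]$, relevant radii are $O(\sqrt{\log m})$. Each endpoint of $I_s$ then jumps at rate $O(\sqrt{\log m})$, by $O(\sqrt{\log m})$. So $|I_m|=O(m\log m)$, except with probability $e^{-cm}$. By Borel–Cantelli we can choose $C$ so that, with probability $1-\varepsilon/2$, no point outside the cone with stage $s\le S$ has an interval meeting $I_s$.

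**Step 3: Induction.** We show, for decreasing $s$, that the webs agree in $I_s\times[-R,0]$. Points whose intervals miss $I_s$ do not affect this window. By (B3), it suffices to treat the finitely many relevant points, which are common to both systems.

At such a point, both dual paths lie in $I_s$. A starting point in the window lies to the right of the dual path exactly when its path first leaves $I_s$ on the right, or stays in $I_s$ and ends to the right of $z$. This condition is the same in both webs. So the dual paths coincide on $[-R,0]$, and $\Psi_z$ preserves the agreement. ∎

Now couple two Brownian jeux de taquin so that they share $(W_S,\Pi_{\le S})$ and are conditionally independent given it. By Lemma 5.4 they coincide for $s\le S$. This proves uniqueness in law, and shows that the process on $[0,S]$ is a function of $(W_S,\Pi_{\le S})$. The same argument applies to the paths started in a strip $\mathbb R\times[-R,0]$.

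With (B1), we obtain the Markov property. Uniqueness gives stationarity. It also gives invariance under rational translations in space and under
$$(x,r,s)\mapsto(cx,\ c^2r,\ s/c)\qquad(c\in\mathbb Q_{>0}).\tag{5.2}$$

This proves existence, uniqueness and part (1) of Theorem 1.3. It also proves Theorem 1.4, apart from the bifurcation times. The limits for distinct $\alpha$ are independent because the pairs $(W_S,\Pi_{\le S})$ that determine them are independent.

### 5.4. Proof of Theorem 1.3(2)

Let $t=\lfloor t(r)\rfloor$. The chain $\lambda_0(t)\supset\lambda_1(t)\supset\cdots$ records the insertion of the reversed and complemented word, so it moves according to the cotransition probabilities. It is $\mathcal F_t$-measurable. Given $\lambda(t)$, it is therefore independent of $(\lambda(t'))_{t'\ge t}$, which determines the paths of $W^{N,0}$ started at times $\ge r$.

Condition on this future and on $\lambda_0(t),\dots,\lambda_{n-1}(t)$, where $n\le SN$. By (R2), the probability that $\gamma_n^N(r)\in[x,x']$ is $(x'-x+o(1))/N$, uniformly and w.o.p. Multiplying the one-step conditional Laplace transforms shows that the points $(\gamma^N_n(r),n/N)$ converge to a unit Poisson process, conditionally on the future. By Lemma 5.1, their limit consists of the points $(\gamma_\omega(r),s)$. ∎

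## 6. Lifetimes and bifurcation times

### 6.1. Matching trees with points

**Proposition 6.1** (Tips and depths). *Theorem 1.3(3) holds, and the rescaled bifurcation times in Theorem 1.4 converge to the depths.*

*Proof.* Along a subsequence, realize the convergences of Proposition 4.4 and Section 5 almost surely. Let $n(\omega)$ be the index of the letter that converges to $\omega\in\Pi$. Distinct points of $\Pi$ have distinct first coordinates.

**Step 1: Every tip comes from a point.** Let $z\in\mathrm{Tip}_r(W_0)$. Choose rational $x<x'$ whose paths from time $r$ both end at $z$. By Proposition 4.4, the two discrete trajectories lie in one tree for large $N$.

By Theorem 1.3(2), some $\omega'$ has $x<\gamma_{\omega'}(r)<x'$. Suppose that our tree has not been consumed before step $n(\omega')$. Then the two trajectories are trajectories of $J^{n(\omega')-1}T$. They enclose $\gamma_{n(\omega')}$ and they merge, so the tree is consumed at that step.

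Its lifetime is thus at most $n(\omega')=O(N)$, and its rescaled direction tends to $z$. Therefore the lifetime is $n(\omega)$ for a point $\omega=(z,s)$ whose stage is at most that of $\omega'$. In particular, $b_{n(\omega)}\le t(r)$ for large $N$.

**Step 2: Convergence of depths.** Conversely, let $\omega=(z,s)$ satisfy $b_{n(\omega)}\le t(r)$ for infinitely many $N$. Then $z\in\mathrm{Tip}_r(W_0)$ by Proposition 4.4. Together with Step 1, this gives $v(\alpha)N^2b_{n(\omega)}^{-1/2}\to d(z)$.

**Step 3: Every point gives a tip.** Let $\omega=(z,s)$. Only finitely many paths with smaller stage come near $(z,0)$, and none of them ends at $z$. So for $r$ close to $0$, they all stay at a positive distance from $\gamma_\omega$ on $[r,0]$. By Lemma 5.1, the same holds for the discrete paths. Repeated use of Lemma 2.1(a) shows that $\gamma_{n(\omega)}$ is a trajectory of $T$ from time $\lfloor t(r)\rfloor$ on. Hence $b_{n(\omega)}\le t(r)$, and Step 2 applies. ∎

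This completes the proof of Theorem 1.4.

**Lemma 6.2** (The variable $\xi$). *The points $(z,s,s\sqrt{d(z)})$, for $(z,s)\in\Pi$, have intensity $dz\,ds\,\mathbb P(\xi\in\cdot)$ for a positive random variable $\xi$. It satisfies $\mathbb E\xi=\pi^{-1/2}$ and $\mathbb E\xi^2\le1$.*

*Proof.* The third coordinate is unchanged by translations and by (5.2). These symmetries form a dense subgroup of a group acting transitively on the pairs $(z,s)$. This gives the product form. Positivity is Step 3 above.

By Theorem 1.3(3), the intensity $\pi^{-1/2}$ of $\mathrm{Tip}_{-1}$ equals $\int_0^\infty\mathbb P(\xi>s)\,ds=\mathbb E\xi$.

The starting points at time $-1$ that lead to a given tip form an interval, its *basin*. Two paths at distance $w$ coalesce within unit time with probability $\operatorname{erfc}(w/2)$. Differentiating twice, basins of length $w$ have intensity $\frac{w}{2\sqrt\pi}e^{-w^2/4}\,dw$. By Step 1 above and Theorem 1.3(2), the stage of a tip whose basin has length $w$ is dominated by an exponential variable of mean $1/w$. Hence
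$$\tfrac12\mathbb E\xi^2=\int_0^\infty s\,\mathbb P(\xi>s)\,ds\le\int_0^\infty\frac{e^{-w^2/4}}{2\sqrt\pi}\,dw=\tfrac12.\qquad∎$$

### 6.2. Proof of Theorem 1.5

**Step 1: A law of large numbers.** Fix $S,u>0$ and an interval $I\subset[0,1]$. Let
$$A_N(\alpha)=\#\{n\le SN:\ \alpha\le z_n\le\alpha+1/N,\ b_n\le(uN)^4\}.$$
These variables are dominated by binomial variables of mean at most $S$. By Theorem 1.4 and Lemma 6.2, their means converge to $\int_0^S\mathbb P(s\sqrt{v(\alpha)}\le u\xi)\,ds$, and their covariances at distinct $\alpha$ tend to zero. Integrating over $\alpha\in I$ and using dominated convergence, we obtain in $L^2$
$$\frac1N\#\{n\le SN:\ z_n\in I,\ b_n\le(uN)^4\}\to\int_0^S\mathbb P\big(U\in I,\ s\sqrt{v(U)}\le u\xi\big)\,ds.\tag{6.1}$$

**Step 2: Part (1).** The tree $\tau_{n+1}$ of $T$ is contained in the $n$-th tree of $JT$, and its entries decrease by one. Since $J$ preserves the law of $T$, the probability $\mathbb P(z_n\in I,\ b_n\le t)$ is nonincreasing in $n$. The integrand in (6.1) is continuous in $s$, because $v(U)$ has no atoms. Taking expectations in (6.1) and differentiating at $S=1$ proves (1).

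**Step 3: Part (2).** Take $I=[0,1]$ and $u=1$. As $S\to\infty$, the right side of (6.1) increases to $\mathbb E\xi\cdot\mathbb E\,v(U)^{-1/2}=K$. This lower bound in probability, together with Proposition 4.5, gives convergence in $L^1$.

**Step 4: Parts (3) and (4).** We have $\sigma^{-1}(n)=\mathcal N(b_n)$. By (2) and monotonicity, $\mathcal N((uN)^4)/N\to Ku$ in probability, locally uniformly in $u$. So (6.1) gives (3).

The limit measure gives mass $\mathbb E\Theta=1$ to the strip where the first coordinate is at most $1$. Hence no mass escapes from that strip, and the ratios $\sigma(k)/k$ have limit law $\mathbb E[\Theta;\,\Theta\in\cdot\,]$.

Finally, $v(z)\sim z$ as $z\to0$, and $v(1-z)=v(z)$. So $y\,\mathbb E[v(U)^{-1/2};\,v(U)^{-1/2}>y]$ is bounded and tends to $4$ as $y\to\infty$. Conditioning on $\xi$ and using dominated convergence gives $x\,\mathbb E[\Theta;\,\Theta>x]\to4\,\mathbb E\xi^2/K^2$. ∎

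## 7. Loss of memory

Put $P_sf(W)=\mathbb E[f(W_0)\mid W_s=W]$. This is a semigroup of contractions of $L^2(\mathsf P)$. By Section 5.3, it preserves the functions of the paths started in a strip $\mathbb R\times[-R,0]$. Such functions are dense as $R\to\infty$, so we fix a rational $R$ and work in that strip.

### 7.1. Convergence to an invariant function

**Lemma 7.1** (Slow acceleration). *For $f\in L^2(\mathsf P)$, $P_Sf$ converges in $L^2$, as $S\to\infty$, to a function invariant under all $P_s$.*

*Proof.* The functions $f-P_\theta f$ span a dense subspace of the orthogonal complement of the invariant functions. So it suffices to show that $P_{S+\theta}f-P_Sf\to0$ for each $\theta>0$. We may assume that $|f|\le1$ and that $f$ depends only on the paths stopped on leaving a window.

On $[0,S]$ put
$$\beta(s)=\frac{c_S}{(s+2)\log(s+2)},\qquad\int_0^S\beta(s)\,ds=\theta.$$
Then $c_S\to0$. Accelerating by $1+\beta$ compresses $S+\theta$ stages into $S$, and gives a driving process of intensity $1+\beta(s)$. In the cone of Lemma 5.4, its relative entropy with respect to the unit Poisson process is at most
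$$\int_0^S2C(s+2)\log(s+2)\,\beta(s)^2\,ds=2C\theta c_S\to0.$$

By Pinsker's inequality, the two driving processes can be coupled to agree in the cone with probability tending to one. Run both dynamics from a common independent web at stage $S$. Lemma 5.4 gives $\|P_{S+\theta}f-P_Sf\|_1\le2\varepsilon+o(1)$, with $\varepsilon$ arbitrary. ∎

If $f$ is invariant, then $f(W_0)=f(W_s)$ almost surely, by equality of norms. It remains to show that invariant indicator functions are constant.

### 7.2. Invariant functions are constant

**Lemma 7.2** (One step preserves the measure). *The map $(z,W)\mapsto(\hat\pi_z(-R),\Psi_zW)$ preserves $dz\otimes\mathsf P$. If $f$ is bounded and invariant, then $f(\Psi_zW)=f(W)$ for almost every $(z,W)$.*

*Proof.* Let $\mu$ be the image of $dz\otimes\mathsf P$ under $(z,W)\mapsto(z,W,\hat\pi_z(-R),\Psi_zW)$, and let
$$\mu_\varepsilon=\frac1\varepsilon\,\mathbb E\sum_{\omega=(z,s)\in\Pi_{\le\varepsilon}}\delta_{(z,\ W_\varepsilon,\ \gamma_\omega(-R),\ W_0)}.$$
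By (B1) and Theorem 1.3(2), the first pair and the last pair of coordinates both have marginal $dz\otimes\mathsf P$ under $\mu_\varepsilon$. By (5.1), replacing $(W_\varepsilon,W_0)$ by $(W_s,W_{s-})$ turns $\mu_\varepsilon$ into $\mu$.

Fix a window and finitely many starting points. Consider the points of $\Pi$ that change one of the corresponding paths, or whose own path meets the window. Their stages form a simple stationary point process of finite intensity. By Korolyuk's theorem [DV03, Section 3.3], the number $\nu$ of these stages in $(0,\varepsilon]$ satisfies $\mathbb E[\nu;\,\nu\ge2]=o(\varepsilon)$.

So $\mu_\varepsilon\to\mu$ on bounded test functions that depend on finitely many paths and have bounded support in one of the two real coordinates. This proves the first claim.

For the second, note that $f$ takes the same value on the two webs $\mu_\varepsilon$-almost everywhere. Approximate $f$ in $L^1(\mathsf P)$ by functions of finitely many paths. When both real coordinates are bounded, the marginal identities make the error uniform in $\varepsilon$. So the equality passes to $\mu$. ∎

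**Proposition 7.3** (Ergodicity). *An invariant indicator function $f$ is constant.*

*Proof.* We show that reweighting by $f$ leaves every path a martingale.

**Step 1: Splitting the strip.** Fix a rational $r\in[-R,0)$. The portions $W^-$ and $W^+$ of the web before and after time $r$ are independent, and together they determine $W$. Put $g(W^-)=\mathbb E[f\mid W^-]$, and let $\Delta_x=\pi_{(x,r)}(0)-x$.

For $u=\hat\pi_z(r)$, the two portions of $\Psi_zW$ are $\Psi_uW^-$ and $\Psi_zW^+$. For rational $x<x'$, the set of $z$ with $x<u<x'$ has length $x'-x+\Delta_{x'}-\Delta_x$. Integrate the identity $f(W)=f(\Psi_zW)$ over this set and over $W^+$. Lemma 7.2, applied to $W^+$, gives
$$\mathbb E\big[f\cdot(\Delta_{x'}-\Delta_x)\mid W^-\big]=\int_x^{x'}\big(g(\Psi_uW^-)-g(W^-)\big)\,du.\tag{7.1}$$
Null sets cause no difficulty here, since Lemma 7.2 makes the law of $\Psi_zW$ absolutely continuous after integration in $z$.

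As $|x|\to\infty$, the centered Gaussian $\Delta_x$ becomes independent of any fixed finite family of paths. So it tends weakly to zero in $L^2$, and
$$\mathbb E[f\Delta_x\mid W^-]\to0\quad\text{boundedly}.\tag{7.2}$$

**Step 2: The function $g$ is unchanged by $\Psi_u$.** For $r=-R$ this is trivial. Otherwise, write $g_u=g(\Psi_uW^-)$. Then
$$\int_{-L}^L\mathbb E(g_u-g)^2\,du=\int_{-L}^L\mathbb E(g_u^2-g^2)\,du-2\,\mathbb E\Big[g\int_{-L}^L(g_u-g)\,du\Big].$$
The last term tends to zero as $L\to\infty$, by (7.1) and (7.2).

For the first term, apply Lemma 7.2 to $W^-$, with dual paths now started at time $r$. In $\Psi_uW^-$, paths starting at time $-R$ to the left of $x=\hat\pi_u(-R)$ end at or to the left of $u$. The same holds on the right. So, almost everywhere, $u$ is the endpoint of the forward path from $(x,-R)$. The first term therefore equals
$$\mathbb E\big[g^2\cdot\big(\hat\pi_L(-R)-\hat\pi_{-L}(-R)-2L\big)\big].$$
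This tends to zero by the argument for (7.2), applied to the dual web. Hence $g_u=g$ almost everywhere.

**Step 3: The martingale property.** By (7.1), $\mathbb E[f\Delta_x\mid W^-]$ does not depend on $x$. By (7.2) it is zero.

Suppose $\mathbb Ef>0$, and let $\mathsf Q=f\,\mathsf P/\mathbb Ef$. Squeezing $\pi_a(r)$ between rational points gives $\mathbb E_{\mathsf Q}[\pi_a(0)\mid W^-]=\pi_a(r)$ for all rational $r\ge r_a$. Thus all the paths are $\mathsf Q$-martingales in their joint filtration. Since $\mathsf Q\ll\mathsf P$, their brackets are unchanged. The martingale characterization gives $\mathsf Q=\mathsf P$, so $f=1$. ∎

Lemma 7.1 and Proposition 7.3 prove Theorem 1.3(4).

### 7.3. Proof of Theorem 1.6

Let $\tilde W^{N,0}$ be the web obtained after resampling the first $k$ letters. For bounded continuous $f$,
$$\operatorname{Cov}\big(f(W^{N,0}),f(\tilde W^{N,0})\big)=\operatorname{Var}\mathbb E\big[f(W^{N,0})\mid z_{k+1},z_{k+2},\dots\big],\tag{7.3}$$
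and this is nonincreasing in $k$.

For $k=\lfloor sN\rfloor$, Theorems 1.4 and 1.3(1) show that the two webs converge jointly to the outputs of a common $W_s$ and two independent Poisson processes. So (7.3) converges to $\operatorname{Var}P_sf$. This tends to $\operatorname{Var}f$ as $s\to0$, by (B3). It tends to $0$ as $s\to\infty$, by Theorem 1.3(4).

By monotonicity, the two webs have equal limits when $k/N\to0$. When $k/N\to\infty$, the conditional expectation in (7.3) becomes constant for every $f$, so the limits are independent.

Reversing a word transposes its shape. So $X_t$ is the position, at time $t+1$, of the sliding path of the word $\alpha,z_t,\dots,z_1$, continued by fresh independent letters. This path has direction $\alpha$ almost surely. Indeed, Theorem 1.1 gives this for almost every $\alpha$, and the position is monotone in $\alpha$.

Take $N=t^{1/4}$. By Step 1 of Lemma 5.2, $N(F(X_t/\sqrt t)-\alpha)$ converges to $\hat\pi_0(-v(\alpha))$, jointly with the web of $z_t,z_{t-1},\dots$. This limit is a function of the web, so the preceding argument applies to it. It is a centered Gaussian of variance $v(\alpha)$. Finally, $v(\alpha)/F'(u)^2=\frac\pi3\sqrt{4-u^2}$. ∎

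## 8. Open problems

### 8.1. The law of $\xi$

The limit shape of $\sigma$ is expressed through the single variable $\xi$, which is defined by the limit dynamics. We know its mean, but we have no closed formula for its law. Theorem 1.5 also leaves open the cycle structure of $\sigma$.

### 8.2. Is the limit still an isomorphism?

By Theorem 1.3(3), $W_0$ determines the first coordinates of the points of $\Pi$. This is the continuum counterpart of reading the set $\{z_n\}$ from the forest. We do not know whether $W_0$ also determines their stages, or whether $\Pi$ determines $W_0$.

### 8.3. Rates and other shapes

The proof of Theorem 1.3(4) gives no rate of mixing. We also expect the same limit for promotion of a uniform standard tableau of a large regular shape, but this would require a replacement for Proposition 3.3.

## References

- [BMP22] P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for β-ensembles, *Comm. Math. Phys.* 390 (2022).
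- [DV03] D. Daley, D. Vere-Jones, *An Introduction to the Theory of Point Processes*, Vol. I, 2nd ed., Springer, 2003.
- [Ful97] W. Fulton, *Young Tableaux*, Cambridge University Press, 1997.
- [GH19] A. Guionnet, J. Huang, Rigidity and edge universality of discrete β-ensembles, *Comm. Pure Appl. Math.* 72 (2019).
- [HH80] P. Hall, C. Heyde, *Martingale Limit Theory and Its Application*, Academic Press, 1980.
- [HW09] C. Howitt, J. Warren, Dynamics for the Brownian web and the erosion flow, *Stochastic Process. Appl.* 119 (2009).
- [JS03] J. Jacod, A. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.
- [Ker00] S. Kerov, Anisotropic Young diagrams and Jack symmetric functions, *Funct. Anal. Appl.* 34 (2000).
- [MaS19] Ł. Maślanka, P. Śniady, Second class particles and limit shapes of evacuation and sliding paths for random tableaux, arXiv:1911.08143.
- [Mou95] T. Mountford, A coupling of infinite particle systems, *J. Math. Kyoto Univ.* 35 (1995).
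- [MS23] M. Marciniak, P. Śniady, Fluctuations of Schensted row insertion, arXiv:2302.03762.
- [MS24] M. Marciniak, P. Śniady, Cumulants of threshold for Schensted row insertion into random tableaux, arXiv:2407.06213.
- [Nek16] N. Nekrasov, BPS/CFT correspondence: non-perturbative Dyson–Schwinger equations and qq-characters, *J. High Energy Phys.* (2016).
- [NRS10] C. Newman, K. Ravishankar, E. Schertzer, Marking (1,2) points of the Brownian web and applications, *Ann. Inst. Henri Poincaré Probab. Stat.* 46 (2010).
- [NT15] J. Norris, A. Turner, Weak convergence of the localized disturbance flow to the coalescing Brownian flow, *Ann. Probab.* 43 (2015).
- [RS15] D. Romik, P. Śniady, Jeu de taquin dynamics on infinite Young tableaux and second class particles, *Ann. Probab.* 43 (2015).
- [RS26] D. Romik, P. Śniady, Jeu de taquin forests and the inverse infinite RSK correspondence, arXiv:2607.24018.
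- [RV96] A. Ramírez, S. R. S. Varadhan, Relative entropy and mixing properties of interacting particle systems, *J. Math. Kyoto Univ.* 36 (1996).
- [SSS17] E. Schertzer, R. Sun, J. Swart, The Brownian web, the Brownian net, and their universality, arXiv:1506.00724.
- [STW00] F. Soucaliuc, B. Tóth, W. Werner, Reflection and coalescence between independent one-dimensional Brownian paths, *Ann. Inst. Henri Poincaré Probab. Stat.* 36 (2000).
- [Urb26] Á. Urbán, The Pólya web, arXiv:2601.12172.
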